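\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\tG}{\widetilde{\mathbb G}_m}
\newcommand{\cG}{\check G}
\newcommand{\cT}{\check T}
\newcommand{\ct}{\check\theta}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
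\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sm}{\mathsf m}
\newcommand{\sy}{\mathsf y}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\IC}{\on{IC}}
\newcommand{\ic}{\on{inf}}

\begin{document}
\title{Derived Satake for loop symmetric spaces: all blocks and loop rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any complex connected reductive group with a pinned involution, we identify the whole spherical derived category of the loop symmetric space with equivariant perfect complexes on the shifted cotangent bundle of the dual variety of involutions. With loop rotation, we identify it with asymptotic Harish-Chandra modules for all the dual symmetric subgroups. This proves two conjectures of T.-H.~Chen, previously known for the quasi-split blocks and in some examples. The proof combines a fusion construction of the spectral action, a Casimir identity for leading terms of convolutions, and a count of irreducible Harish-Chandra modules.
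\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Fix a complex connected reductive group $\cG$ with Langlands dual $G$, and write $F=\bC((t))$, $\calO=\bC[[t]]$. A pinned involution $\ct_0$ of $\cG$, possibly the identity, defines an involution $\ct(\gamma)(t)=\ct_0(\gamma(-t))$ of $\cG(F)$. The loop symmetric space is
\[\check X_{\ct}(F)=\{x\in\cG(F)\mid x\ct(x)=1\}\cong\cG(F)/\cG(F)^{\ct},\]
with action $g\cdot x=gx\ct(g)^{-1}$. Let $\theta_0$ be the pinned involution of $G$ corresponding to $\ct_0$. Let $\theta$ be a quasi-split involution in the inner class of $\on{Chev}\circ\theta_0$; it is unique up to conjugacy. The dual variety
\[X_\theta=\{g\in G\mid g\theta(g)=1\}=\bigsqcup_{i\in I}G/K_i\]
is a finite union of symmetric spaces, with Cartan decompositions $\fg=\fk_i\oplus\fp_i$.

Assuming $G$ adjoint, Chen \cite[Theorems 1.1 and 1.2]{C1} described the subcategory of $D^b_{\cG(\calO)}(\check X_{\ct}(F))$ generated under the Hecke action by the dualizing sheaf $\omega_e$ of the base orbit. It is equivalent to $\Perf^G(T^*(G/G^\theta)[2])$. He conjectured that the whole category is governed by all of $X_\theta$ \cite[Conjecture 1.5]{C1}. In \cite[Conjectures 2.7 and 2.8]{C2} he extended the conjecture to all reductive groups and to loop rotation. He proved these statements there for the quasi-split blocks, and treated instances attached to $U(p,q)$, $GL_1(\mathbb H)$ and $GL_2(\mathbb R)$. As both papers record, D.~Davis arrived at similar conjectures independently.

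On the abelian level, Chen and Yi \cite{CY1,CY2,CY3} classified the orbits, proved parity vanishing and semisimplicity, and matched the simple perverse sheaves with $\bigsqcup_i\on{Irr}(K_i)$. The $t$-exactness of the Hecke action and a $\Rep(G)$-linear form of that matching are announced in \cite[Theorem 2.6]{C2}. We do not use the announced results.

We prove both conjectures in general.

\begin{thm}\label{main1}
For every pair $(\cG,\ct_0)$ there is an equivalence of dg categories
\[D^b_{\cG(\calO)}(\check X_{\ct}(F))\cong\Perf^G(T^*X_\theta[2])\cong\bigoplus_{i\in I}\Perf^{K_i}(\fp_i^*[2]),\]
compatible with the actions of the two sides of the derived Satake equivalence for $\cG$. The simple perverse sheaves correspond to the modules $\tau\otimes\Sym(\fp_i[-2])$ with $\tau\in\on{Irr}(K_i)$.
\end{thm}

Let $s\in\tG=\mathbb G_m$ act on loops by $t\mapsto s^2t$. Let $D_\hbar(X_\theta)$ be the Rees algebra of differential operators, with $\hbar$ and vector fields in degree $2$.

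\begin{thm}\label{main2}
There is an equivalence of dg categories
\[D^b_{\cG(\calO)\rtimes\tG}(\check X_{\ct}(F))\cong\Perf^G(D_\hbar(X_\theta))\cong\bigoplus_{i\in I}\Perf(U_\hbar(\fg),K_i),\]
compatible with the loop rotation equivariant derived Satake equivalence. The middle term consists of weakly equivariant perfect modules, and the last of perfect asymptotic $(\fg,K_i)$-modules.
\end{thm}

Both statements are deduced in Section \ref{formal} from the following computation.

\begin{thm}\label{main3}
There are simple perverse sheaves $\delta_i$, $i\in I$, with the following properties, where $\delta=\bigoplus_i\delta_i$. Every simple perverse sheaf is a summand of $V\star\delta$ for some $V\in\Rep(G)$, and there is a $G$-equivariant isomorphism of graded $\bC[\hbar]$-algebras
\[\Ext^*_{\cG(\calO)\rtimes\tG}(\delta,\bC[G]\star\delta)\cong D_\hbar(X_\theta)\]
compatible with the quantum moment maps from $U_\hbar(\fg)$.
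\end{thm}

The argument of \cite{C1} passes through equivariant cohomology and the Kostant--Rallis section. It needs $\fp_i$ to contain regular elements of $\fg$, which fails outside the quasi-split case. We argue differently, in three steps.

First, moving a Hecke modification from $t=z$ to $t=-z$ produces a central action of functions on a variety of involutions. Brackets with these functions split off the factor $\Sym(\fp_i)$ from the Ext algebra, and leave an algebra $\sB$ on which $\fk_i$ acts by inner derivations. Second, the leading terms of convolutions show that $\sB$ is a matrix algebra. Third, a count of simple modules at $\hbar=1$ shows that every $i\in I$ occurs and that the matrices have size one.

Several of the tools are adapted from elsewhere. Fusion comes from \cite{MV}, and global models for loop spaces from \cite{GN}. The first step is a local counterpart of the spectral action of Nadler and Yun \cite{NY}; a spectral action for the twistor line is constructed in \cite[Section 3.4]{C2}. The splitting is a form of Kashiwara's lemma. The Casimir identity is modeled on the relation between lowest $K$-types and infinitesimal characters \cite{V}. The final count is the one underlying Vogan duality, as presented in \cite{AdC}.

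\subsection{Examples}
For $\cG=SL_2$ we have $X_\theta=PGL_2/PO_2\sqcup\on{pt}$. The category for $SL_2(F)/SL_2(\bC((t^2)))$ is therefore the sum of the block found in \cite{C1} and a copy of $D^b\Rep(PGL_2)$.

For $\cG=E_8$ there are three blocks, with $\fk_i$ of types $D_8$, $E_7\times A_1$ and $E_8$. Only the first is quasi-split.

\subsection{Twistor $\bP^1$}
By Koszul duality, Theorem \ref{main1} describes the spherical category in terms of coherent sheaves on a stack of local systems on the twistor line \cite[Section 1.4]{C1}. Together with the derived Matsuki equivalence announced in \cite{C1,C2}, it gives the unramified geometric Langlands equivalence proposed there, following \cite{BZN}. We neither use nor prove the Matsuki equivalence. We also do not treat the tamely ramified conjecture or the Whittaker normalization, and we do not compare our labeling of simple objects with that of \cite{CY3}.

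\subsection{Organization}
Section \ref{prelim} collects the geometric input. Section \ref{fusion} constructs the spectral action, and Section \ref{ext} uses it to split the Ext algebras. Section \ref{leading} studies leading terms of convolutions. Section \ref{proofs} proves the main theorems.

\section{Loop symmetric spaces}\label{prelim}
\subsection{Notation}
Let $\cT$ be the torus of the pinning, $\mathrm W$ the Weyl group, and $\Lambda=X_\bullet(\cT)$ the weight lattice of $G$. Roots, dominance and $\rho$ refer to $G$, and $V_\mu$ is the irreducible representation with highest weight $\mu$. Put
\[\mu^*=-w_0\ct_0(\mu),\qquad\bar\mu=(\mu+\mu^*)/2,\]
and call $\mu$ \emph{symmetric} if $\mu=\mu^*$. Fix a positive definite form on $\Lambda_{\mathbb R}$ invariant under $\mathrm W$ and $*$, and extend it to an invariant form on $\fg$. Let $\{\xi_a\}$ be an orthonormal basis and $\Omega_\fg=\sum\xi_a^2$.

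A \emph{twisted involution} is an element $w\in\mathrm W$ with $\ct_0(w)=w^{-1}$. Its Tits lift $n_w\in\cG$ satisfies \cite[Section 5]{AV}
\begin{equation}\label{tits}
n_w\ct_0(n_w)=(-1)^{\rho-w\rho}.
\end{equation}
Let $\sigma$ be an involution of a torus $S$. The lattice $X_\bullet(S)$ is a sum of $a$ trivial modules, $b$ sign modules and some copies of $\bZ[\bZ/2]$, and then
\begin{equation}\label{tori}
|H^1(\sigma,S)|=2^a,\qquad|\pi_0(S^\sigma)|=2^b.
\end{equation}

\subsection{Orbits and parity vanishing}
Write $\calY=\cG(\calO)\backslash\check X_{\ct}(F)$. Complexes have coefficients in $\bC$, are bounded and constructible, and are supported on finitely many orbits. We use the $*$-sheaf theory, which is equivalent to the $!$-theory \cite[Section 2.3]{C2}. Let $\calP$ be the category of perverse sheaves. It depends on a dimension theory, which we fix in Section \ref{global}.

\begin{thm}[Chen--Yi]\label{CY}
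(1) The group $\cG(F)$ acts transitively on $\check X_{\ct}(F)$. The $\cG(\calO)$-orbits correspond, by $x=t^\lambda n$, to the $\cG$-classes of pairs consisting of a cocharacter $\lambda$ and an element $n\in\cG$ with
\[\Ad_n\ct_0(\lambda)=-\lambda,\qquad n\ct_0(n)=(-1)^\lambda.\]
The stabilizer of $x$ is an extension of the reductive stabilizer $S_x\subset\cG$ of $(\lambda,n)$ by a connected pro-unipotent group. The locus with given dominant $\lambda$ is a finite disjoint union of orbits, each open in it.

(2) Orbit closures are placid. Each orbit has a transversal slice which is contracted by a twisted loop rotation. Every equivariant local system on an orbit is $\tG$-equivariant.

(3) An orbit in the closure of an orbit $O$ has even codimension there. The stalks and costalks of $\IC(O,\calL)$ lie in degrees congruent to $\dim O$ modulo $2$. The category $\calP$ is semisimple.
\end{thm}

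Part (1) is \cite[Propositions 9 and 25, Theorem 13]{CY1}; see also \cite[Section 4]{CY3}. Parts (2) and (3) are \cite[Section 4, Lemma 14, Proposition 19, Theorems 32 and 36]{CY2}. The latter paper is written over $\overline{\mathbb F}_p$. Its slices are defined in the same way over $\bC$, and parity vanishing passes to $\bC$ by spreading out. The results are used over $\bC$ in \cite[Sections 2.2 and 2.3]{C2}.

The dominant conjugate of $\lambda$ is symmetric. We call it the \emph{type} of the orbit, and of the simple perverse sheaves attached to the orbit. A simple perverse sheaf is \emph{regular} if its type is regular.

Let $\hbar\in H^2_{\tG}(\on{pt})$ be the pull-back of the standard generator along $s\mapsto s^2$. We write $\Ext^*$ for Ext groups on $\calY$ and $\Ext^*_\hbar$ for their $\tG$-equivariant versions. The subgroup $\{(s^{-\lambda},s)\}\subset\cG\times\tG$ fixes $x=t^\lambda n$ and commutes with $S_x$. Hence restriction $H^*_{\cG\times\tG}(\on{pt})\to H^*_{S_x\times\tG}(\on{pt})$ is given by
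\begin{equation}\label{restr}
f(\xi,\hbar)\mapsto f(\xi-\hbar\lambda/2,\hbar).
\end{equation}

\begin{lemma}\label{parity}
Let $\calF,\calF'\in\calP$.

(1) $\Ext^*(\calF,\calF')$ is even and finitely generated over $H^*_{\cG}(\on{pt})$. The $\bC[\hbar]$-module $\Ext^*_\hbar(\calF,\calF')$ is free, with reduction $\Ext^*(\calF,\calF')$.

(2) Suppose both sheaves are supported on a closed union of orbits $Z$, and let $U\subset Z$ be open. Restriction to $U$ is surjective on $\Ext^*$ and on $\Ext^*_\hbar$. Its kernel is spanned by morphisms factoring through shifts of simple perverse sheaves supported on $Z\setminus U$.
\end{lemma}
\begin{proof}
The cohomology of $BS_x$ with coefficients in a local system is even and finite over $H^*_{\cG}(\on{pt})$. So for each orbit $j:O\to\calY$, the complexes $j^*\calF$ and $j^!\calF'$ are sums of shifted local systems, and the spectral sequence of the stratification degenerates. Thus $\Ext^*(\calF,\calF')$ is filtered by the groups $\Ext^*(j^*\calF,j^!\calF')$, and likewise with rotation. This gives (1) and the surjectivity.

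For the same reason, maps $j^*\calF\to\calL[k]$ and $\calL[k]\to j^!\calF'$ lift to maps $\calF\to\IC(O,\calL)[k']$ and $\IC(O,\calL)[k']\to\calF'$. So the graded piece for $O$ is spanned by morphisms factoring through the sheaves $\IC(O,\calL)$. Induction on the orbits describes the kernel.
\end{proof}

\subsection{Reminder on derived Satake}
Let $\IC_V$ be the spherical perverse sheaf attached to $V\in\Rep(G)$, and write $V\star\calF$ for its convolution with $\calF$ along the action $g\cdot x$. Let $U_\hbar=U_\hbar(\fg)$, with $\fg$ in degree $2$.

\begin{thm}[\cite{BF}]\label{BF}
There are isomorphisms $\Ext^*_\hbar(\IC_V,\IC_{V'})\cong(\Hom(V,V')\otimes U_\hbar)^G$, compatible with composition. Under them $1_V\star b=1\otimes b$, while $b\star1_V$ is obtained from $b$ by the homomorphism
\[U_\hbar\to\End(V)\otimes U_\hbar,\qquad\xi\mapsto\hbar\,\xi\otimes1+1\otimes\xi.\]
For $V=V'=\bC$ one gets the Harish-Chandra isomorphism $H^*_{\cG\times\tG}(\on{pt})\cong U_\hbar^G$.
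\end{thm}

The reductive case follows from the semisimple and toral cases, since the Satake category of $\cG$ is a full monoidal subcategory of that of $\cG_{ad}\times\cG_{ab}$.

Let $Q\in H^4_{\cG}(\on{pt})$ be our quadratic form, so that $Q=\sum\xi_a^2+\hbar^2|\rho|^2$ in $U_\hbar$. Put $\eta_V=\sum\xi_a\otimes\xi_a\in\Ext^2_\hbar(\IC_V,\IC_V)$. Then
\begin{equation}\label{eta}
Q\star1_V-1_V\star Q=2\hbar\,\eta_V+\hbar^2\,\Omega_\fg|_V.
\end{equation}

\section{Fusion and the spectral action}\label{fusion}
\subsection{A global model}\label{global}
For a $\cG$-bundle $\calE$ on $\bP^1$, let $\ct\calE$ be its pull-back along $t\mapsto-t$, twisted by $\ct_0$. Let $\calZ_r\to\bA^r$ classify a point $z=(z_1,\dots,z_r)$, a bundle $\calE$, and an isomorphism $\phi:\ct\calE\to\calE$ away from $\{0,\pm z_1,\dots,\pm z_r\}$ with $\phi\circ\ct(\phi)=1$. We also require the fiber of $(\calE,\phi)$ at $\infty$ to be isomorphic to the trivial torsor with the involution $\ct_0$. Bounding the poles of $\phi$ gives closed substacks which are algebraic and locally of finite type. The fiber of $\calZ_r$ over $0$ is $\calZ_0$.

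Restriction to the formal disc at $0$ defines $\pi:\calZ_0\to\calY$. This map is formally smooth. Indeed, equivariant bundles on the affine curves $\bP^1\setminus0$ and $\on{Spec}F$ have unobstructed deformations which are unique up to isomorphism, so any deformation on the disc can be glued to one on $\bP^1\setminus 0$. Hence $\pi$ is smooth over the finite type approximations of $\calY$.

By transitivity in Theorem \ref{CY}(1), the preimage of the orbit of $x$ is $\on{Aut}(x)\backslash\mathbf{Fl}$. Here $\mathbf{Fl}$ is the scheme of $\ct$-equivariant bundles of the given kind at $\infty$, trivialized on the disc at $0$. It is the thick flag scheme $\cG(F)^{\ct}/\cG[t^{-1}]^{\ct}$. Its Birkhoff strata are infinite dimensional affine spaces of finite codimension \cite{Ka}, so its cohomology is even. Any two of its components are joined by a modification at $\infty$, because the polynomial loops $t^\mu\ct(t^\mu)$ meet every component of $\cG(F)^{\ct}$ \cite{PR}.

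The stack $\pi^{-1}(O)$ is smooth, and it is equidimensional by Riemann--Roch. We use the dimension theory $\dim O=\dim\pi^{-1}(O)$. Thus $\calF$ is perverse exactly when $\pi^*\calF$ is.

\begin{lemma}\label{faithful}
For $\calF,\calF'\in\calP$, the functor $\pi^*$ is injective on $\Ext^*(\calF,\calF')$. A morphism $\pi^*\calF\to\pi^*\calF'$ which is invariant under modifications at $\infty$ descends to $\calY$.
\end{lemma}
\begin{proof}
Let $\calL$ be a local system on $O$. The Leray spectral sequence of $\pi^{-1}(O)\to O$ with coefficients in $\calL$ is even. So $H^*(\pi^{-1}(O),\calL)$ is even and contains $H^*(O,\calL)$. By smoothness, $\pi^*$ commutes with taking stalks and costalks along orbits. The spectral sequence of Lemma \ref{parity} therefore also degenerates on $\calZ_0$, and $\pi^*$ is injective on its graded pieces.

In degree $0$, a morphism upstairs is a collection of locally constant $\on{Aut}(x)$-equivariant maps from $\mathbf{Fl}$ to spaces $\Hom(\calL_x,\calL'_x)$. Invariance under modifications makes these maps constant.
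\end{proof}

\subsection{Monodromy of Hecke operators}
\begin{prop}\label{y}
(1) The action of $\Rep(G)$ preserves $\calP$.

(2) There is an extension $1\to G\to G^+\to\bZ/2\to1$, acting on the based root datum of $G$ by $*$, together with involutions $\sy_{V,\calF}$ of $V\star\calF$ for $V\in\Rep(G^+)$ and $\calF\in\calP$. They are natural in $V$, equal to $1$ and $-1$ for the two characters of $\bZ/2$, and have the following properties.

(a) $\sy_{V\otimes V',\calF}=\sy_{V,V'\star\calF}\circ(1\star\sy_{V',\calF})$. For $V'\in\Rep(G)$, the commutativity constraint takes $\sy_{V,V'\star\calF}$ to $1_{V'}\star\sy_{V,\calF}$.

(b) $\sy_V$ commutes with $1_V\star a$ for every $a\in\Ext^*(\calF,\calF')$.

(c) $\sy_{V,\calF}$ anticommutes with $\eta_V\star1_\calF$ in $\Ext^2(V\star\calF,V\star\calF)$.
\end{prop}
\begin{proof}
Let $\widetilde\calZ_r$ classify $z\in\bA^r$, a point $(\calE_0,\phi_0)$ of $\calZ_0$, and successive modifications of $\calE_0$ at $z_r,\dots,z_1$. Transporting $\phi_0$ to the last bundle gives a map $m:\widetilde\calZ_r\to\calZ_r$. For spherical perverse sheaves $\calS_j$ put
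\[\calM=\calM(\calS_1,\dots,\calS_r;\calF)=m_!(\calS_1\tilde\boxtimes\cdots\tilde\boxtimes\calS_r\tilde\boxtimes\pi^*\calF),\]
using the local coordinates $t-z_j$. The twisted product is locally an external product which is constant along $\bA^r$, and $m$ is proper on its support. So $\calM$ is universally locally acyclic over $\bA^r$.

Let $U\subset\bA^r$ be the locus where the points $0,\pm z_j$ are distinct. Over $U$ the map $m$ is an isomorphism: one recovers $\calE_0$ by replacing $\calE$ with $\ct\calE$ near each $z_j$. There $\calM$ is the pull-back of $\calS_1\boxtimes\cdots\boxtimes\calS_r\boxtimes\calF$ under the map taking the germs of $\phi$ at $z_1,\dots,z_r,0$. By local acyclicity, $\calM[r]$ is the intermediate extension of its restriction to $U$, and all fibers of $\calM$ are perverse. The fiber at $0$ is $\pi^*(\calS_1\star\cdots\star\calS_r\star\calF)$. This proves (1).

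Let $\iota$ be pull-back along the map $g\mapsto\ct(g)^{-1}$ of $\cG(\calO)\backslash\cG(F)/\cG(\calO)$. This map extends to the Beilinson--Drinfeld Hecke stacks, so $\iota$ is a symmetric monoidal involution for the fusion product. It preserves parities, so it also respects the sign-modified commutativity constraint. We have $\iota V_\mu\cong V_{\mu^*}$. By Tannakian duality, the $\iota$-equivariant objects form $\Rep(G^+)$ for an extension as stated.

The sign change $s_j:z_j\mapsto-z_j$ acts on $\calZ_r$, leaving $(\calE,\phi)$ unchanged. Since $\phi\circ\ct(\phi)=1$, the germs of $\phi$ at $z_j$ and $-z_j$ differ by $g\mapsto\ct(g)^{-1}$. If $\calS_j=\IC_V$ with $V\in\Rep(G^+)$, this makes $\calM|_U$ equivariant for $s_j$, and the structure extends uniquely over $\bA^r$. For $r=1$ we obtain an involution of the fiber $\pi^*(V\star\calF)$ at $0$. Modifications at $\infty$ of a fixed relative position are smooth correspondences which do not affect the construction. By uniqueness of the extension, the involution is invariant under them. It descends to $\sy_{V,\calF}$ by Lemma \ref{faithful}.

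For (a) take $r=2$ and evaluate at the origin. Restricting first to $z_2=0$ shows that the structure for $s_1$ gives $\sy_{V,V'\star\calF}$. The structure for $s_2$ gives $1\star\sy_{V',\calF}$, because $\calM(\calS_1,\calS_2;\calF)$ is obtained from $\calM(\calS_2;\calF)$ by a Hecke operator at $z_1$. Restricting first to $z_1=z_2$ shows that the structure for $s_1s_2$ gives $\sy_{V\otimes V',\calF}$. Finally, the complexes for the two orders of the modifications agree over $U$, hence everywhere. At the origin this identification is the commutativity constraint, up to a sign which cancels in (a).

For (b) and (c) take $r=1$. Morphisms $a:\calF\to\calF'[k]$ and $b:\calS\to\calS'[l]$ induce a morphism of the complexes $\calM$. Over $U$, the sign change takes $b\boxtimes a$ to $\iota(b)\boxtimes a$. By local acyclicity the fiber at $0$ is computed by nearby cycles, so the same relation holds there. It then holds on $\calY$ by Lemma \ref{faithful}. Taking $b=1$ gives (b). The map $g\mapsto\ct(g)^{-1}$ commutes with loop rotation and exchanges $Q\star1$ with $1\star Q$. So \eqref{eta} gives $\iota(\eta_V)\equiv-\eta_{\iota V}$ modulo $\hbar$, and (c) follows.
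\end{proof}

Put $X=\{y\in G^+\setminus G\mid y^2=1\}$. It is a smooth affine scheme on which $G$ has finitely many orbits, all open. We will see in Section \ref{count} that $X\cong X_\theta$.

\section{De-equivariantized Ext algebras}\label{ext}
\subsection{Blocks}
For $\calF,\calF'\in\calP$ set
\[\sA_\hbar(\calF,\calF')=\Ext^*_\hbar(\calF,\bC[G]\star\calF'),\qquad\sA=\sA_\hbar/\hbar\sA_\hbar.\]
These are the morphisms of a graded category with $G$-action, in degrees $\ge0$, whose invariants are the Ext groups. In it $V\star\calF$ is identified with $V\otimes\calF$. Theorem \ref{BF} provides homomorphisms $\sm=\sm_\calF:U_\hbar\to\sA_\hbar(\calF,\calF)$ with
\begin{equation}\label{moment}
\sm_{V\star\calF}(\xi)=\hbar\,\xi\otimes1+1\otimes\sm_\calF(\xi),\qquad[\sm(\xi),a]=\hbar\,\xi\cdot a
\end{equation}
for $\xi\in\fg$ and any morphism $a$. The second formula follows from the first, since $\sm(\xi)$ commutes with invariant morphisms $\calF\to V\star\calF'[k]$.

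The matrix coefficients of $\sy_{V,\calF}\in(\End(V)\otimes\sA^0(\calF,\calF))^G$ define, by Proposition \ref{y}(a), an equivariant homomorphism $\bC[X]\to\sA^0(\calF,\calF)=\sA^0_\hbar(\calF,\calF)$. By (a) and (b), it commutes with all morphisms of $\sA$. So $\calP$ splits into $\Rep(G)$-stable \emph{blocks}, indexed by the $G$-orbits in $X$, with no Ext between different blocks. We do not yet know that every block is nonzero.

Until Section \ref{count}, fix $y\in X$ and work in its block. Let $K=G^y$, let $\fg=\fk\oplus\fp$ be the Cartan decomposition, and let $\mathfrak m_y\subset\bC[X]$ be the maximal ideal. The category $\sE=\sA/\mathfrak m_y\sA$ carries a $K$-action, and
\[\sA=\on{Ind}_K^G\sE,\qquad\sE^K=\Ext^*.\]

\subsection{Splitting off $\Sym(\fp)$}
Let $\tilde\fk\subset\bC[G/K]\otimes\fg$ be the kernel of the map to vector fields. For $\zeta=\sum f_j\otimes\xi_j$ put $\sm(\zeta)=\sum f_j\sm(\xi_j)$.

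\begin{prop}\label{split}
(1) There is a $K$-stable graded subcategory $\sB\subset\sE$, with $\sB^0=\sE^0$, such that $\sm$ induces isomorphisms $\Sym(\fp[-2])\otimes\sB(\calF,\calF')\cong\sE(\calF,\calF')$.

(2) We have $\sm(\fk)=0$ in $\sE$. For $\zeta\in\tilde\fk$ we have $\sm(\zeta)=\hbar\,\tilde\nu(\zeta)$ with $\tilde\nu(\zeta)\in\sA^0$.

(3) The fiber of $\tilde\nu$ at $y$ is a $K$-equivariant Lie algebra map $\nu=\nu_\calF:\fk\to\sB^0(\calF,\calF)$, and $[\nu(\xi),b]=\xi\cdot b$ for every morphism $b$ of $\sB$.
\end{prop}
\begin{proof}
(1) For $f\in\bC[X]$, commutators with $f$ in $\sA_\hbar$ are divisible by $\hbar$, and $\sA_\hbar$ has no $\hbar$-torsion. So $\partial_f=\hbar^{-1}[f,-]$ is a derivation of $\sA$ of degree $-2$. These derivations are $\bC[X]$-linear, commute with each other, and satisfy $\partial_{ff'}=f\partial_{f'}+f'\partial_f$. Hence they descend to $\sE$, where $\partial_f$ depends only on $df(y)\in\fp^*$.

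By \eqref{moment}, the elements $\sm(\xi)$ are central in $\sE$, and $\partial_f\sm(\xi)=-(\xi\cdot f)(y)$. Thus $\sE(\calF,\calF')$ is a module over the Weyl algebra of $\fp\oplus\fp^*$. The action of $\fp^*$ is locally nilpotent for degree reasons. Such a module is the tensor product of $\Sym(\fp)$ with the joint kernel of $\fp^*$. We define $\sB$ to be this kernel.

(2) At $y$, Proposition \ref{y}(c) reads $\sum(\xi_a+\Ad_y\xi_a)|_V\otimes\sm(\xi_a)=0$. Taking $V$ faithful gives $\sm(\fk)=0$ in $\sE$. By homogeneity $\sm(\zeta)$ vanishes in $\sA$, so it is divisible by $\hbar$.

(3) Dividing $[\sm(\zeta),a]$ by $\hbar$ gives, in $\sA$,
\[[\tilde\nu(\zeta),a]=\sum f_j\,(\xi_j\cdot a)+\sum\partial_{f_j}(a)\,\sm(\xi_j).\]
If the value $b$ of $a$ at $y$ lies in $\sB$, the second sum vanishes at $y$, and the first equals $\zeta(y)\cdot b$. Taking $b=\nu(\xi')$ and using equivariance shows that $\nu$ preserves brackets.
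\end{proof}

\subsection{The action of $\Rep(K)$}
Every $\tau\in\Rep(K)$ is a summand of some $V\in\Rep(G)$. The corresponding idempotent in $\End_K(V)\subset(\End(V)\otimes\sB^0(\calF,\calF))^K=\End(V\star\calF)$ defines a summand $\tau\star\calF$. This is an action of $\Rep(K)$ on the block, and
\begin{equation}\label{Kaction}
\sB(\tau\star\calF,\tau'\star\calF')=\Hom(\tau,\tau')\otimes\sB(\calF,\calF'),\qquad\nu_{\tau\star\calF}(\xi)=\xi\otimes1+1\otimes\nu_\calF(\xi).
\end{equation}
If $V\in\Rep(G^+)$, then $\sy_{V,\calF}$ is the endomorphism defined by $y\in\End_K(V)$.

A \emph{chamber} is a $K$-conjugacy class of $y$-stable Borel subgroups of $G$. The chambers are the closed $K$-orbits in the flag variety \cite{Sp}. Choose a $y$-stable Borel pair $T\subset B$ and put $T_K=T^y$. Through $B$ we identify $X^\bullet(T)$ with $\Lambda$. Then $X^\bullet(T_K)=\Lambda/(1-*)\Lambda$, the Cartan subalgebra $\ft_K$ of $\fk$ is dual to the space of symmetric weights, and restriction to $\ft_K$ is $\mu\mapsto\bar\mu$. In particular $X^\bullet(T_K^\circ)=\bar\Lambda$. Write $\rho=\rho_c+\rho_n$ for the half sums of the positive weights of $\ft_K$ in $\fk$ and in $\fp$.

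For $\mu$ regular and dominant, let $\tau_{B,\mu}\subset V_\mu$ be the $K$-module generated by the $B$-highest weight vector. It is irreducible, being induced from the irreducible $K^\circ T_K$-module with highest weight $\mu|_{T_K}$. For fixed $\mu$, it determines the chamber of $B$.

The algebra $U(\fk)^K$ commutes through $\nu$ with all morphisms in $\sB^K$. It acts on a simple object $\calF$ by a character. We regard this character as an orbit $\ic(\calF)\subset\ft_K^*$ of $N_K(T)$, by the Harish-Chandra isomorphism. Let $L(\gamma)$ be the simple $\fk$-module with highest weight $\gamma$ for $B\cap K^\circ$. Call $\gamma$ a \emph{highest weight of $\calF$} if the kernel of $\nu_\calF:U(\fk)\to\sB^0(\calF,\calF)$ annihilates $L(\gamma)$. By Duflo's theorem \cite{Du}, every primitive ideal is the annihilator of some $L(\gamma)$, so highest weights exist.

\begin{lemma}\label{inf}
Let $\calF$ be simple and $\tau\in\Rep(K)$.

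(1) If $\chi\in\ic(\calF)$ and $\calG$ is a simple summand of $\tau\star\calF$, then $\ic(\calG)$ contains $\chi+\beta$ for some weight $\beta$ of $\tau$.

(2) If $\gamma$ is a highest weight of $\calF$, then $U(\fk)^K$ acts semisimply on $\tau\otimes L(\gamma)$. Each character which occurs is $\ic(\calG)$ for a simple summand $\calG$ of $\tau\star\calF$.
\end{lemma}
\begin{proof}
By \eqref{Kaction}, part (1) is Kostant's theorem on the infinitesimal characters of a tensor product \cite{Ko}, applied to the left $\fk$-module $\sB^0(\calF,\calF)$. For (2), formula \eqref{Kaction} shows that the kernel of $\nu_{\tau\star\calF}$ annihilates $\tau\otimes L(\gamma)$. It remains to note that $\tau\star\calF$ is a finite sum of simple objects.
\end{proof}

\section{Leading terms of convolutions}\label{leading}
\subsection{Translation of orbits}
If $\calF$ has type $\lambda$, every summand of $V_\mu\star\calF$ has type $\le\lambda+2\bar\mu$.

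\begin{lemma}\label{top}
Let $\calF$ be simple of type $\lambda$. Let $\mu$ be dominant and orthogonal to all roots orthogonal to $\lambda$.

(1) $V_\mu\star\calF$ has exactly one simple summand $\calF_\mu$ of type $\lambda+2\bar\mu$, and it has multiplicity one. The map $\calF\mapsto\calF_\mu$ is a bijection between the simple objects of types $\lambda$ and $\lambda+2\bar\mu$.

(2) There is a finite set of simple objects such that every simple object is $\calF_\mu$ with $\calF$ in this set and $\mu$ symmetric.
\end{lemma}
\begin{proof}
For $x=t^\lambda n$ with $\lambda$ dominant we have
\begin{equation}\label{translate}
x'=t^\mu\cdot x=t^{\lambda+2\bar\mu}(-1)^{\mu^*}n.
\end{equation}
The cocharacters $\lambda$ and $\lambda+2\bar\mu$ have the same centralizer, and $\mu^*$ is central in it. By Theorem \ref{CY}(1), $x\mapsto x'$ is a bijection between the orbits of the two types, and $S_{x'}=S_x$.

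The convolution of the Schubert varieties for $\mu,\lambda,\mu^*$ is an isomorphism over the open orbit of its image. So $t^\mu$ is the only modification of type $\le\mu$ which brings $x'$ to type $\le\lambda$. The stalk of $V_\mu\star\calF$ at $x'$ is therefore a shift of the stalk of $\calF$ at $x$, as a representation of $S_x$. This proves (1). Part (2) follows from (1) and Gordan's lemma, applied to each face of the cone of symmetric dominant weights.
\end{proof}

Clearly $(\calF_\mu)_\beta=\calF_{\mu+\beta}$. Let $\sigma=w_0\ct_0$, which acts on $\Lambda$ by $\mu\mapsto-\mu^*$. For regular $\lambda$ we have $n\in\cT n_{w_0}$ and $S_x=\cT^\sigma$.

\begin{lemma}\label{torsor}
Consider the $\cT$-classes of pairs $(\lambda,n)$ as in Theorem \ref{CY}(1), with $\lambda\in\Lambda$ and $n\in\cT n_{w_0}$. Under \eqref{translate} they form a torsor for $\Lambda/(1-*)\Lambda$. In particular $\lambda/2\in\rho+\bar\Lambda$ for all of them.
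\end{lemma}
\begin{proof}
Write $n=un_{w_0}$. By \eqref{tits}, we are classifying solutions of $u\sigma(u)=(-1)^{\lambda-2\rho}$, with $\lambda$ symmetric, modulo $u\sim vu\sigma(v)^{-1}$. We may treat each indecomposable summand of $(\Lambda,*)$ separately. On a trivial summand, $\lambda-2\rho$ must be even and $u$ is unique up to equivalence. On a sign summand, $\lambda-2\rho=0$ and $u=\pm1$. On $\bZ[\bZ/2]$, we have $\lambda-2\rho=(k,k)$, with one class for each $k$. In the three cases we get a torsor for $\bZ$, $\bZ/2$ and $\bZ$, as required.
\end{proof}

\subsection{Chambers of regular objects}
\begin{lemma}\label{chamber}
For each regular $\calF$ in the block there is a unique chamber $B$ such that $\calF_\beta\subset\tau_{B,\beta}\star\calF$ for all regular dominant $\beta$. The objects $\calF_\mu$ have the same chamber as $\calF$.
\end{lemma}
\begin{proof}
For dominant $\mu$, let $J_\mu\subset V_\mu$ be the largest $K$-submodule such that $J_\mu\star\calF$ does not contain $\calF_\mu$. By multiplicity one, $V_\mu/J_\mu$ is irreducible. The object $V_\beta\star J_\mu\star\calF$ has no summand of the top type. So $J=\bigoplus J_\mu$ is an ideal in the ring $\bigoplus V_\mu$ of sections of line bundles on the flag variety.

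Since $J_\mu\ne V_\mu$ for all $\mu$, the zero locus of $J$ is nonempty. It is closed and $K$-stable, so it contains a $y$-stable Borel subgroup. Let $B$ be an opposite $y$-stable Borel subgroup. Evaluation at this point of the zero locus kills $J_\beta$ but not the $B$-highest weight vector. Hence $\tau_{B,\beta}\not\subset J_\beta$, which proves existence. Uniqueness holds because $\tau_{B,\beta}$ determines the chamber.

Finally $\calF_{\mu+\beta}\subset V_\mu\star\tau_{B,\beta}\star\calF\cong\tau_{B,\beta}\star V_\mu\star\calF$. By comparison of types, this summand lies in $\tau_{B,\beta}\star\calF_\mu$.
\end{proof}

\begin{lemma}\label{inject}
Two regular objects of the block which are attached to the same orbit and have the same chamber are isomorphic.
\end{lemma}
\begin{proof}
Let $\calF=\IC(O,\calL)$ with $x=t^\lambda n\in O$, and view $\calL$ as a character of $\pi_0(\cT^\sigma)$. Let $\beta$ be symmetric, regular and dominant, and extend $V_\beta$ to $G^+$. Then $\sy$ acts on $\calF_\beta$ by the scalar $\epsilon$ by which $y$ acts on $\tau_{B,\beta}$. So $\epsilon$ depends only on the chamber. The elements $\beta(-1)$ generate $\pi_0(\cT^\sigma)$. It is therefore enough to show that
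\begin{equation}\label{sign}
\epsilon=c\cdot\calL(\beta(-1))
\end{equation}
with $c$ independent of $\calL$.

Consider the family $x_z=(t-z)^\beta\cdot x=(z^2-t^2)^\beta x$. It defines a meromorphic isomorphism $\phi$ on the trivial bundle over $\bA^1$, depending only on $z^2$. Near $\infty$ we have $x_z=(1-z^2/t^2)^{\beta/2}\cdot x_0$, and $x_0=g\cdot1$ for some $g\in\cG(\bC((t^{-1})))$. Gluing by $(1-z^2/t^2)^{\beta/2}g$ extends the family to an $s_1$-equivariant section $\bA^1\to\calZ_1$.

Over each point of this section, the support of the twisted product has the single point given by the modification $(t-z)^\beta$ of $x$. So $\calM(\IC_{V_\beta};\calF)$ pulls back to a constant sheaf of rank one. Its equivariant structure is a scalar, which equals $\epsilon$ at $z=0$. At $z\neq0$, the germ of $x_z$ at $t=0$ is identified with $x$ in two ways, by $(t-z)^\beta$ and by $(t+z)^\beta$. They differ by the automorphism $((t-z)/(t+z))^\beta$ of $x$, whose value at $t=0$ is $\beta(-1)$. The remaining factor comes from $\IC_{V_\beta}$ and does not involve $\calL$. This proves \eqref{sign}.
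\end{proof}

\subsection{The Casimir identity}
Choose the basis $\{\xi_a\}$ adapted to $\fk\oplus\fp$, and write $\Omega_\fg=\Omega_\fk+\Omega_\fp$. For simple $\calF$, let $\Omega_\fk(\calF)$ be the scalar $\nu_\calF(\Omega_\fk)$. It equals $(\chi,\chi)-|\rho_c|^2$ for $\chi\in\ic(\calF)$.

\begin{lemma}\label{casimir}
Let $\calF$ be regular, of type $\lambda$ and chamber $B$. For symmetric regular dominant $\beta$,
\[\Omega_\fk(\calF_\beta)-\Omega_\fk(\calF)=|\beta|^2+2(\lambda/2+\rho_n,\beta).\]
\end{lemma}
\begin{proof}
Work in $\End(V)\otimes\sA_\hbar(\calF,\calF)$ with $V=V_\beta$, and put $\eta=\sum\xi_a\otimes\sm(\xi_a)$. The element $\sy$ is invariant, so it commutes with $\hbar\xi+\sm(\xi)$. Thus $\sy\,\sm(\xi)\sy^{-1}=\sm(\xi)+\hbar(\xi-\sy\xi\sy^{-1})$, and
\[\eta+\sy\eta\sy^{-1}=\sum(\xi_a+\sy\xi_a\sy^{-1})\sm(\xi_a)+\hbar\sum\sy\xi_a\sy^{-1}(\xi_a-\sy\xi_a\sy^{-1}).\]
By Proposition \ref{split}(2), this equals $2\hbar D$ for an endomorphism $D$ of $V\star\calF$ of degree $0$. The value of $D$ at $y$ is
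\[D=\sum_{\xi_a\in\fk}\xi_a\otimes\nu(\xi_a)-\Omega_\fp|_V.\]

We evaluate $D$ on $\calF_\beta$ in two ways. First take the stalk of $V\star\calF$ at $t^\beta\cdot x$, equivariantly for the twisted rotation which fixes this point. It is free of rank one over $\bC[\hbar]$. By \eqref{restr}, the classes $Q\star1$ and $1\star Q$ act on it by $\hbar^2|\lambda/2+\beta|^2$ and $\hbar^2|\lambda/2|^2$. Since $\Omega_\fg|_V=(\beta,\beta+2\rho)$, formula \eqref{eta} shows that $\eta$ acts by $\hbar(\lambda/2-\rho,\beta)$. So does $\sy\eta\sy^{-1}$. Hence $D=(\lambda/2-\rho,\beta)$ on $\calF_\beta$.

On the other hand $\calF_\beta\subset\tau_{B,\beta}\star\calF$. On $\tau_{B,\beta}$ we have $\Omega_\fk=(\beta,\beta+2\rho_c)$ and $\Omega_\fp=2(\beta,\rho_n)$. By \eqref{Kaction},
\[D=\tfrac12\big(\Omega_\fk(\calF_\beta)-\Omega_\fk(\calF)-(\beta,\beta+2\rho_c)\big)-2(\beta,\rho_n)\]
on $\calF_\beta$. Comparing the two values gives the lemma.
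\end{proof}

\begin{prop}\label{asymp}
Fix $\calF$ in the block, a $y$-stable Borel pair $T\subset B$, and elements $\kappa\in\Lambda$ and $\chi_0\in\ft_K^*$. Let $N$ be large, and let $\calG$ be a simple summand of $V_{2N\rho+\kappa}\star\calF$ such that $\chi=\chi_0+2N\rho$ lies in $\ic(\calG)$. Then $\calG$ is regular with chamber $B$, and its type $\lambda$ satisfies
\[\chi=\lambda/2+\rho_n.\]
\end{prop}
\begin{proof}
We may assume $\calF$ is simple. Bounds below are uniform in $N$ and $\calG$. We have $\lambda\le\lambda'$ for a dominant weight $\lambda'=4N\rho+O(1)$. By Lemma \ref{top}(2), $\calG$ is a summand of $V_\mu\star\calF'$ with $\calF'$ in a fixed finite set and $2\mu=\lambda+O(1)$. Lemma \ref{inf}(1) then gives $|\lambda|\ge4N|\rho|-O(1)$. Therefore
\[(\lambda'-\lambda,\lambda')\le(\lambda'-\lambda,\lambda'+\lambda)=|\lambda'|^2-|\lambda|^2=O(N).\]
The weight $\lambda'-\lambda$ is a sum of positive roots, and each positive root pairs with $\lambda'$ to at least a positive multiple of $N$. So $\lambda=4N\rho+O(1)$. In particular $\calG$ is regular. Let $B'$ be its chamber, and let $\rho_n'$ be the corresponding half sum.

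Fix a symmetric regular dominant $\beta$. By Lemma \ref{inf}(1), $\ic(\calG_\beta)$ contains $\chi+\beta'$ for a weight $\beta'$ of $\tau_{B',\beta}$. Lemma \ref{casimir} says that
\begin{equation}\label{compare}
|\beta'|^2+2(\chi,\beta')=|\beta|^2+2(\lambda/2+\rho'_n,\beta).
\end{equation}
There are finitely many possibilities for $\beta'$ and $\rho_n'$. Comparing the terms of order $N$ gives $(\rho,\beta')=(\rho,\beta)$ for large $N$. The only weight space of $V_\beta$ with this property is the $B$-highest one. So $\beta'=\beta$ and $\tau_{B',\beta}=\tau_{B,\beta}$, which means that $B'$ and $B$ define the same chamber. Now \eqref{compare} reads $(\chi-\lambda/2-\rho_n,\beta)=0$. Apply this to finitely many $\beta$ which span $\ft_K^*$.
\end{proof}

\section{Relative derived Satake equivalence}\label{proofs}
\subsection{Generators of a block}
Call an object $\delta$ of the block \emph{$\fk$-trivial} if $\nu_\delta=0$. By Proposition \ref{split}(3), $K^\circ$ then acts trivially on $\sB(\delta,\delta)$. Whenever $K^\circ$ acts trivially on $\sB^0(\delta,\delta)$, we have
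\begin{equation}\label{ss}
\sB^0(\delta,\delta)\rtimes\pi_0(K)\cong\End(\bC[\pi_0(K)]\star\delta).
\end{equation}
Since $\calP$ is semisimple, $\sB^0(\delta,\delta)$ is then a finite dimensional semisimple algebra.

\begin{prop}\label{exist}
Every simple object $\calF$ of the block is a summand of $\tau\star\delta$ for some $\tau\in\Rep(K)$ and some simple $\fk$-trivial $\delta$.
\end{prop}
\begin{proof}
We first show that every highest weight $\gamma$ of every simple object $\calF$ is a dominant character of $T_K^\circ$. The module $V_{2N\rho}\otimes L(\gamma)$ has a highest weight vector of weight $\gamma+2N\rho$. By Lemma \ref{inf}(2) and Proposition \ref{asymp}, we get $\gamma+\rho_c+2N\rho=\lambda/2+\rho_n$ for some regular type $\lambda$. By Lemma \ref{torsor},
\[\gamma=(\lambda/2-\rho)+2\rho_n-2N\rho\in\bar\Lambda=X^\bullet(T_K^\circ).\]

Suppose $\langle\gamma,\alpha^\vee\rangle=-k<0$ for a simple root $\alpha$ of $\fk$. Choose an irreducible $K^\circ$-module $\tau_0$ with highest weight $\mu$ such that $l=\langle\mu,\alpha^\vee\rangle\ge k$ and $l\equiv k\bmod2$. Consider the part of $\tau_0\otimes L(\gamma)$ with weights in $\gamma+\mu-\mathbb N\alpha$. On it, $\Omega_\fk$ acts as a nonzero multiple of the Casimir of $\mathfrak{sl}_2^\alpha$ plus a constant. As an $\mathfrak{sl}_2$-module it is the tensor product of the simple Verma module $M(-k)$ with the irreducible module of highest weight $l$. Its principal block is self-dual and is filtered by $M(0)$ and $M(-2)$. So that block is the projective cover of $M(-2)$, on which the Casimir is not semisimple. This contradicts Lemma \ref{inf}(2). Hence $\gamma$ is dominant.

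Thus $L(\gamma)$ is a representation of $K^\circ$. Choose $\tau\in\Rep(K)$ containing it. By Lemma \ref{inf}(2), $\tau^*\star\calF$ has a simple summand $\delta$ with $\rho_c\in\ic(\delta)$. By adjunction, $\calF$ is a summand of $\tau\star\delta$.

All highest weights of $\delta$ are dominant, hence zero. So the augmentation ideal is the only primitive ideal containing $\ker\nu_\delta$, and a power of it lies in $\ker\nu_\delta$. It follows that $\nu_\delta$ kills $[\fk,\fk]$ and takes nilpotent values on the center of $\fk$. The adjoint action of $\nu_\delta(\xi)$ on $\sB^0(\delta,\delta)$ is then both nilpotent and semisimple, so it is zero. Therefore \eqref{ss} applies, and the central nilpotent elements $\nu_\delta(\xi)$ vanish.
\end{proof}

\begin{prop}\label{matrix}
If $\delta\ne0$ is $\fk$-trivial, then $\sB(\delta,\delta)$ is a matrix algebra concentrated in degree $0$.
\end{prop}
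\begin{proof}
Put $R=\sB^0(\delta,\delta)$ and $\Gamma=\pi_0(T_K)$. The character group $\widehat\Gamma$ is the torsion subgroup of $\Lambda/(1-*)\Lambda$. Fix representatives $\kappa\in\Lambda$ for its elements. The functor $\sB^0(\delta,-)$ identifies the category of summands of the objects $\tau\star\delta$ with finite dimensional $K$-equivariant $R$-modules. Since $\nu_\delta=0$, the invariant $\ic$ becomes the infinitesimal character of the underlying $\fk$-module.

Let $N\ge1$. The stabilizer in $K$ of the $K^\circ$-type with highest weight $2N\rho$ is $K^\circ T_K$. So taking the highest weight space of weight $2N\rho$ identifies the simple objects in this category with $2N\rho+\rho_c\in\ic$ with the simple $\Gamma$-equivariant $R$-modules $M$, twisted by the character $2N\rho$ of $T_K$. Denote these objects by $\calG(M,N)$. They are the simple summands of the objects $\tau_{B,2N\rho+\kappa}\star\delta$. By Proposition \ref{asymp}, for large $N$ they are regular with chamber $B$ and type
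\[\lambda_N=2(2N\rho+\rho_c-\rho_n).\]

Fix $N'$ such that all $\beta=2N'\rho+\kappa$ are regular and dominant. Multiplying highest weight vectors shows that $\calG(M\otimes\kappa,N+N')$ is a summand of $V_\beta\star\calG(M,N)$. It has the top type, so
\[\calG(M,N)_{2N'\rho+\kappa}\cong\calG(M\otimes\kappa,N+N').\]
Given $M$ and $M'$, Lemma \ref{torsor} gives a unique $\kappa\in\widehat\Gamma$ such that $\calG(M,N)_{2N'\rho+\kappa}$ and $\calG(M',N)_{2N'\rho}$ are attached to the same orbit. By Lemma \ref{inject} they are then isomorphic. So $\widehat\Gamma$ permutes the simple factors of the semisimple algebra $R\rtimes\Gamma$ simply transitively. Hence $R=(R\rtimes\Gamma)^{\widehat\Gamma}$ is a matrix algebra.

Applying this to a sum of two $\fk$-trivial objects shows that each is a summand of some $\tau$ acting on the other. By Proposition \ref{exist}, $\delta$ generates the block. So $\calG=\bigoplus_M\calG(M,N)$ is the sum of all simple objects of the block with $2N\rho+\rho_c\in\ic$.

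It remains to treat positive degrees. The group $\Hom_K(\tau_{B,2N\rho},\tau_{B,2N\rho+\kappa}\otimes\sB^k(\delta,\delta))$ is the weight space of $\sB^k(\delta,\delta)$ for the character $-\kappa$ of $\Gamma$. So it suffices to show that $C=\sB(\calG,\calG)^K$ lies in degree $0$. By Proposition \ref{split} there is a retraction $\sE\to\sE/\sm(\fg)\sE\cong\sB$. It exhibits $C$ as a quotient of $\Ext^*(\calG,\calG)$ killed by $H^{>0}_{\cG}(\on{pt})$. By Lemma \ref{parity}(1), $C$ is finite dimensional, so its elements of positive degree are nilpotent.

Restrict such an element $b$ to the locus of type $\lambda_N$. By Lemma \ref{inject}, $\calG$ has rank at most one on each orbit there. Its Ext algebra on that locus is thus a product of copies of the reduced ring $H^*(B\cT^\sigma)$, and $b$ restricts to zero. By Lemma \ref{parity}(2), $b$ is a sum of morphisms factoring through simple objects $\calG'$ of smaller type. Those in other blocks contribute nothing. For the others $\ic(\calG')$ differs from that of the summands of $\calG$, so $\sB(\calG,\calG')^K=0$. Applying the retraction gives $b=0$.
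\end{proof}

Suppose the block is nonzero, and choose a simple $\fk$-trivial object $\delta$. We have just seen that it generates the block. We also have $\sB(\delta,\delta)=\End(P)$ for a projective representation $P$ of $\pi_0(K)$, which is irreducible because $\End(\delta)=\bC$. So $\sA^0(\delta,\delta)$ is the algebra of sections of the flat bundle $G\times^K\End(P)$.

By \eqref{moment} and the vanishing of $\tilde\nu$, the map $\sA^0(\delta,\delta)\rtimes U_\hbar\to\sA_\hbar(\delta,\delta)$ kills $\tilde\fk$. It therefore induces a homomorphism
\begin{equation}\label{twisted}
\sA^0(\delta,\delta)\otimes_{\bC[G/K]}D_\hbar(G/K)\longrightarrow\sA_\hbar(\delta,\delta).
\end{equation}
Modulo $\hbar$ this is an isomorphism by Proposition \ref{split}(1). Both sides are nonnegatively graded and free over $\bC[\hbar]$, so \eqref{twisted} is an isomorphism.

\subsection{Counting simple modules}\label{count}
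\begin{prop}\label{counting}
Every block is nonzero and has $\dim P=1$. Moreover $X\cong X_\theta$ as $G$-varieties.
\end{prop}
\begin{proof}
Let $\calP_1$ be the category with the objects of $\calP$ and with morphisms $\Ext^*_\hbar/(\hbar-1)$. A module over it is a linear functor to vector spaces. The algebra $U(\fg)^G$ acts centrally on $\calP_1$. Let $\mathbf n$ be the number of isomorphism classes of simple modules with the infinitesimal character of the trivial representation. For a twisted involution $w$ put
\[c(w)=|H^1(w\ct_0,\cT)|\cdot|\pi_0(\cT^{w\ct_0})|.\]
We bound $\mathbf n$ from both sides by $\sum_wc(w)$.

\emph{Lower bound.} Enumerate the orbits in a sequence refining the closure order, and let $O$ be the orbit of $x=t^\lambda n$. Consider the full subcategory of $\calP_1$ of sheaves supported on $O$ and the earlier orbits. By Lemma \ref{parity}(2), restriction to $O$ is a full functor from it onto the corresponding category of local systems on $O$. Modules over the latter are modules over
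\[\bC[\on{Lie}S_x]^{S_x^\circ}\rtimes\pi_0(S_x).\]
The simple ones are indexed by the $S_x$-classes of pairs consisting of a semisimple element $\xi\in\on{Lie}S_x$ and an irreducible representation of $\pi_0(Z_{S_x}(\xi))$. Each gives a simple module over the subcategory, which is the restriction of a unique simple $\calP_1$-module. Different data give different modules, since $O$ is the first orbit whose sheaves the module does not kill. By \eqref{restr}, the infinitesimal character is $\xi-\lambda/2$.

For a twisted involution $w$ take $\lambda=\rho-w\rho$, $\xi=-(\rho+w\rho)/2$ and $n=un_w$, where $u\in\cT$ satisfies $u\cdot w\ct_0(u)=1$. By \eqref{tits}, these are data of the above kind. The element $\xi-\lambda/2=-\rho$ is regular and conjugate to $\rho$. So two such triples $(\lambda,n,\xi)$ can be conjugate only under $\cT$, and $Z_{S_x}(\xi)=\cT^{w\ct_0}$. This produces $c(w)$ simple modules for each $w$. Hence $\mathbf n\ge\sum_wc(w)$.

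\emph{Upper bound.} Consider a nonzero block. Its modules are the $G$-equivariant modules over $\sA_\hbar(\delta,\delta)/(\hbar-1)$. By \eqref{twisted}, taking the fiber at $y$ identifies them with $(\fg,K)$-modules carrying a compatible action of $\End(P)$ which commutes with $\fg$. Here $\fg$ acts by the difference between the derivative of the $G$-action and $\sm$. So the two actions of $U(\fg)^G$ differ by the antipode, which preserves the trivial infinitesimal character.

Let $\widetilde K\to K$ be a finite central extension, pulled back from $\pi_0(K)$, which acts linearly on $P$. Our modules are then the $(\fg,\widetilde K)$-modules on which the kernel acts as it does on $P^*$. By Beilinson--Bernstein localization \cite{BB}, the simple ones with trivial infinitesimal character are indexed by a $K$-orbit $K\cdot b$ in the flag variety $\mathcal B$, together with an irreducible representation of $\pi_0(\widetilde K_b)$ with that central character. For a given orbit, the squares of the dimensions of these representations add up to $|\pi_0(K_b)|$. Therefore
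\begin{equation}\label{upper}
\mathbf n\le\sum_{(y,b)\in G\backslash(X\times\mathcal B)}|\pi_0(G_{y,b})|.
\end{equation}
Equality holds only if all blocks are nonzero and all these representations have dimension one.

Now fix a Borel pair $T\subset B$ of $G$. The $G$-orbits on $X\times\mathcal B$ correspond to the $T$-classes of elements $y\in X$ normalizing $T$, and $\pi_0(G_{y,B})=\pi_0(T^y)$ \cite{Sp}. Such an element acts on $\Lambda$ by $-w\ct_0$ for a twisted involution $w$. For fixed $w$, the set of $T$-classes is empty or a torsor for $H^1(y,T)$. By \eqref{tori}, the contribution of $w$ to \eqref{upper} is $0$ or $c(w)$. Hence $\mathbf n\le\sum_wc(w)$.

\emph{Conclusion.} All the inequalities are equalities. So every block is nonzero and every $w$ occurs. An element $y_0\in X$ with $w=1$ takes $B$ to the opposite Borel subgroup, so $\Ad_{y_0}$ is quasi-split. It lies in the inner class of $\on{Chev}\circ\theta_0$. After conjugation we may assume $\Ad_{y_0}=\theta$, and then $g\mapsto gy_0$ is an isomorphism $X_\theta\cong X$.

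Finally, in any block let $b$ lie in the open $K$-orbit of $\mathcal B$. This orbit is connected, so $\pi_0(\widetilde K_b)\to\pi_0(\widetilde K)$ is surjective. Thus $P^*$ is one of the irreducible representations counted above, and $\dim P=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Choose a simple $\fk$-trivial object $\delta_i$ in each block. It generates its block by Propositions \ref{exist} and \ref{matrix}. By Proposition \ref{counting} and \eqref{twisted}, $\sA_\hbar(\delta_i,\delta_i)\cong D_\hbar(G/K_i)$, compatibly with $\sm$. There are no morphisms between different blocks.
\end{proof}

\subsection{Purity and formality}\label{formal}
\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Theorem \ref{main3} gives
\[\Ext^*_\hbar(V\star\delta,V'\star\delta)\cong(\Hom(V,V')\otimes D_\hbar(X_\theta))^G.\]
By \eqref{moment}, the graded Satake category of Theorem \ref{BF} acts on these groups as free Harish-Chandra bimodules act on free $D_\hbar(X_\theta)$-modules. Reducing modulo $\hbar$ gives the same statement for $\bC[T^*X_\theta[2]]$. The objects $V\star\delta$ generate the bounded derived category under shifts, cones and summands. It remains to show that the monoidal dg category on the sheaves $\IC_V$ and its module category on the sheaves $V\star\delta$ are simultaneously formal. We use weights, as in \cite[Section 6]{BF}. The argument is the same with and without rotation.

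Mixed Hodge modules on stacks have a six functor formalism at the level of $\infty$-categories \cite{Tu}, which we apply to the finite type approximations. After adjoining a square root of the Tate twist, lift the sheaves $\IC_V$ and $\delta_i$ to pure objects of weight $0$, equivariant for rotation. Their iterated convolutions are pure of weight $0$ by properness. They are pointwise pure, because on a contracted slice the stalk and the costalk at the center are the cohomology and the compactly supported cohomology of the slice. The groups $H^k(BS_x,\calL)$ are pure of weight $k$. By the filtration in Lemma \ref{parity}, every $\Ext^k$ between these objects is pure of weight $k$. The same holds on the affine Grassmannian.

The monoidal category and its module are thus enriched in complexes of mixed Hodge structures whose $k$-th cohomology has weight $k$. Deligne's splitting lifts the forgetful functor to a symmetric monoidal functor into graded complexes \cite{CH}. Our complexes land in the monoidal subcategory of those whose part of weight $k$ has cohomology only in degree $k$. Taking cohomology is a symmetric monoidal equivalence from this subcategory to graded vector spaces. This proves the simultaneous formality.

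Now pass to idempotent complete pretriangulated envelopes. The monoidal category gives the dg form of the derived Satake equivalence, and the module category gives the first equivalence in each theorem. The second is restriction to the fibers over the base points of the orbits $G/K_i$. Finally, the objects $\tau\star\delta_i$ with $\tau\in\on{Irr}(K_i)$ are the simple perverse sheaves, by \eqref{Kaction} and the equality $\sB(\delta_i,\delta_i)=\bC$.
\end{proof}

\begin{remark}
The object $\delta_i$ is unique up to a character of $\pi_0(K_i)$. If $G$ is adjoint, then $\sA(\omega_e,\omega_e)\cong\bC[T^*(G/G^\theta)]$ by \cite[Theorem 1.1]{C1}. So $\omega_e$ corresponds, up to shift, to a character of $G^\theta$. After twisting by this character, Theorem \ref{main1} sends $\omega_e$ to the structure sheaf of $T^*(G/G^\theta)$, as in \cite[Theorem 1.2]{C1}.
\end{remark}

\end{document}
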